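\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fpbar}{\overline{\mathbf{F}}_p}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
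\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sig}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\ov}{\overline}
\newcommand{\red}{\mathrm{red}}
\newcommand{\JH}{\mathrm{JH}}
\newcommand{\PS}{\mathrm{PS}}
\renewcommand{\SS}{\mathrm{SS}}
\newcommand{\RG}[1]{\langle#1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cind}{c-Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\title{Subquotients of universal supersingular representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a finite unramified extension $K\ne\Qp$ of $\Qp$ and a Serre weight $\sig$ for $\GL_n(K)$, $n\ge2$, that is sufficiently generic or, for $p>n+1$, lies in the lowest alcove. We determine the irreducible subquotients of the universal supersingular representation of weight $\sig$: every irreducible smooth $\Fpbar$-representation with the right central character occurs. More generally, so does every representation of countable dimension with this central character that is generated by its pro-$p$ Iwahori invariants. For generic $\sig$, the proof carries out weight cycling along a chain of non-closed points of the Emerton--Gee stack.
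\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The mod $p$ Langlands correspondence for $\GL_2(\Qp)$ rests on an explicit list of the irreducible representations of that group. The attempt to make such a list for other groups leads to the following objects.

Let $K/\Qp$ be a finite extension and $n\ge2$. Write $\rG=\GL_n(K)$ and $\rK=\GL_n(\cO_K)$, and let $\rZ$ be the group of scalar matrices. A \emph{Serre weight} is an irreducible smooth $\Fpbar$-representation $\sig$ of $\rK\rZ$. The endomorphism algebra of $\cind_{\rK\rZ}^\rG\sig$ is a polynomial ring in Hecke operators $T_1,\dots,T_{n-1}$, and the \emph{universal supersingular representation of weight $\sig$} is
\[
\SS(\sig)=\cind_{\rK\rZ}^{\rG}\sig/(T_1,\dots,T_{n-1}).
\]
Every irreducible admissible supersingular representation is a quotient of some $\SS(\sig)$. One would therefore like to know what $\SS(\sig)$ is made of.

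For $\GL_2(\Qp)$ it is irreducible \cite{Bre03}. For $n=2$ and $K\neq\Qp$ it is much larger. Under various hypotheses it has infinitely many irreducible quotients \cite{BP}, has non-supersingular constituents \cite{Mor,Sch}, and is not admissible \cite{Sch,Hen}. For $n\ge3$, Feng, Lee, Li, McDonald and Reddy \cite{FLLMR} proved that $\SS(\sig)$ is non-admissible and of infinite length when $K$ is unramified and $\sig$ is deep in one of the alcoves they call special. They do so by finding infinitely many principal series, all of one weight, among its subquotients. These results leave open which irreducible representations occur.

\subsection{Result and method}
Throughout the paper, $K/\Qp$ is unramified of degree $f\ge2$. We write $\rI_1$ for the pro-$p$ Iwahori subgroup. The terms \emph{deep} and \emph{$p$-small} are recalled in \S\ref{sub:notation}.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
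Let $\sig$ be a Serre weight with central character $\zeta$. Assume one of the following:
\begin{enumerate}[(a)]
\item $\sig$ is $4n$-deep (in an arbitrary alcove);
\item $p>n+1$ and $\sig$ is $p$-small;
\item $n=2$.
\end{enumerate}
Let $\pi$ be a smooth $\Fpbar$-representation of $\rG$ of countable dimension with central character $\zeta$, generated by $\pi^{\rI_1}$. Then $\pi$ embeds in a quotient of $\SS(\sig)$.
\end{thm}

An irreducible smooth representation has countable dimension and non-zero $\rI_1$-invariants. So we obtain a complete answer to the question above.

\begin{cor}
For such $\sig$, the irreducible subquotients of $\SS(\sig)$ are exactly the irreducible smooth representations $\pi$ of $\rG$ with central character $\zeta$, admissible or not. For each of them, $\pi^{\oplus\mathbf N}$ is a subquotient. So is $\SS(\sig')$ for every Serre weight $\sig'$ with central character $\zeta$.
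\end{cor}

Thus the constituents of $\SS(\sig)$ remember neither the weight nor the vanishing of the Hecke operators. Theorem \ref{thm:intro} is a linear analogue of the theorem of Higman, Neumann and Neumann that every countable group embeds in a quotient of the free group on two generators. Case (b) includes the trivial weight, and concerns the lowest alcove, which \cite[\S5]{FLLMR} identifies as an obstacle to the method used there. We do not treat $K=\Qp$, which is allowed in \cite{FLLMR}; see Remark \ref{rmk:scope}.

The proof has two parts. First we show that the conclusion of Theorem \ref{thm:intro} holds for $\cind_{\rK\rZ}^\rG\sig'$ in place of $\SS(\sig)$, for every $\sig'$ and every $p$ (Theorem \ref{thm:cind}). This reduces to a computation for $\GL_2$, in which the weights change by operations familiar from \cite{BP,Hen}.

The harder part is to find one whole compact induction among the subquotients of $\SS(\sig)$. In case (b) we do this locally. A Coxeter element placed at a single embedding of $K$ gives a class in the cohomology of the unipotent radical that survives to the Koszul complex of the $T_i$.

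In case (a) we start from the idea of \cite{FLLMR}: apply the weight cycling of \cite{EGH} to automorphic forms, at a Galois representation lying on two components of the Emerton--Gee stack. There, all of $T_1,\dots,T_{n-1}$ have to vanish along a single divisor, and this is why the alcove must be special. We instead make the operators vanish one at a time along a chain of specializations
\[
x_0\rightsquigarrow x_1\rightsquigarrow\cdots\rightsquigarrow x_n
\]
of non-closed points. At each of $x_1,\dots,x_{n-1}$ the local geometry comes from $\GL_2$, whatever the alcove. A single patched module sees the whole chain. Going backwards along the chain, we prove that the relevant weights are modular. Going forwards, weight cycling leads from $\sig$ to a weight whose Hecke eigenvalues at $x_n$ are algebraically independent, and such a weight generates a compact induction. We never need to know the set of Serre weights at the end of the chain.

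\subsection{Notation}\label{sub:notation}
Let $k$ be the residue field of $K$ and $q=p^f$. Our coefficient field is a large finite extension $E/\Qp$, with integers $\cO$ and residue field $\F=\cO/\varpi$. Number the embeddings $\iota_j:K\to E$ by $j\in\Z/f\Z$ so that $\iota_{j+1}(x)\equiv\iota_j(x)^p \bmod p$ for $x\in\cO_K$. After an unramified twist, \emph{we assume that $p\in\rZ$ acts trivially on all Serre weights}. They are then defined over $\F$.

Let $B=TU$ be the upper triangular Borel subgroup of $G=\GL_n$, with opposite $\ov B=T\ov U$ and Weyl group $W$. Roman letters denote $K$-points. A subscript $0$ denotes $\cO_K$-points, and a subscript $m\ge1$ on $\rT,\rU,\ov\rU$ denotes the kernel of reduction modulo $p^m$. The Iwahori subgroup is $\rI=\rU_0\rT_0\ov\rU_1$. The simple roots $\al_1,\dots,\al_{n-1}$ are also viewed as characters $\rT_0\to\F^\times$ through $\iota_0$. Put $\eta=(n-1,\dots,1,0)$ and $\om_i=(1,\dots,1,0,\dots,0)$ with $i$ ones. For $\mu\in\Z^n$ put $t_\mu=\mu(p)$ and $\rU^\mu=t_\mu\rU_0t_\mu^{-1}$. Let $\Lambda=\Z^n/\Z\om_n$. Through $\mu\mapsto t_\mu$, the domain $\F[\Lambda]$ acts on every representation of $\rT/p^\Z$.

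Serre weights are written $F(\lam)$ with $\lam=(\lam_j)_j$ dominant and $p$-restricted. We call $F(\lam)$ \emph{$m$-deep} if all $\RG{\lam_j+\eta,\beta^\vee}$, for $\beta$ a root, are at distance more than $m$ from $p\Z$. We call it \emph{$p$-small} if they are all at most $p$. We write $Y'\preceq Y$ if $Y'$ is isomorphic to a subquotient of $Y$.

\section{Representation theory}\label{sec:rep}

In this section, representations are smooth and $p\in\rZ$ acts trivially, unless stated otherwise. In \S\ref{sub:prelim} and \S\ref{sub:cind} one may replace $\F$ by $\Fpbar$.

\subsection{Preliminaries}\label{sub:prelim}
Put $V(\sig)=\cind_{\rK\rZ}^\rG\sig$. The \emph{highest weight} of $\sig$ is the character of $\rT_0$ on the line $\sig^{\rI_1}$. Each smooth character $\chi$ of $\rT_0$ is the highest weight of a unique $\sig_\chi=F(\lam)$ such that for every simple root $\al$ some $\RG{\lam_j,\al^\vee}$ is non-zero. Put
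\[
V_\chi=V(\sig_\chi),\qquad \PS_\chi=\Ind_{\ov\rB}^\rG\cind_{\rT_0\rZ}^{\rT}\chi .
\]
On $\rU_0$-invariant vectors we have the commuting operators $h_i=\sum_{u\in\rU_0/\rU^{\om_i}}ut_{\om_i}$. Their product $h=h_1\cdots h_{n-1}$ is $\sum_{u\in\rU_0/\rU^\eta}ut_\eta$. We use the following facts from \cite[\S\S2, 3, 6]{Her} and \cite{HV}.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If $\sig,\sig'$ have the same highest weight, then $\Hom_\rG(V(\sig),V(\sig'))\ne0$.
\item\label{H2} The $\F[\Lambda]$-module $\Hom_\rG(V(\sig),\PS_\chi)$ is free of rank one if $\sig$ has highest weight $\chi$, and is zero otherwise. Its non-zero elements are injective and carry $T_i$ to multiplication by $t_{\om_i}\in\F[\Lambda]$.
\item\label{H3} A generator identifies $\PS_\chi$ with $V_\chi[(T_1\cdots T_{n-1})^{-1}]$, an increasing union of copies of $V_\chi$.
\item\label{H4} A non-zero $U(k)$-invariant function in $\Ind_{\ov B(k)}^{G(k)}\chi$ supported on the big cell generates $\sig_\chi$. For any $Y$, evaluation at a highest weight vector carries the action of $T_i$ on $\Hom_\rK(\sig_\chi,Y)$ to that of $h_i$.
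\end{enumerate}

\begin{lem}\label{lem:devissage}
\begin{enumerate}
\item Every non-zero subrepresentation of $\PS_\chi$ contains a copy of $V(\sig)$ for each $\sig$ of highest weight $\chi$.
\item The class of all smooth representations $Y$ of $\rG$ with $V_\chi\not\preceq Y$ is closed under subquotients, extensions and arbitrary sums. Here $\rZ$ may act on $Y$ in any way.
\end{enumerate}
\end{lem}
\begin{proof}
A non-zero subrepresentation contains a Serre weight, so (1) follows from \ref{H1} and \ref{H2}. For (2), let $V_\chi=Y_1/Y_2$ with $Y_1\subset Y$, and let $Y'\subset Y$. If $Y_1\cap Y'$ has non-zero image in $V_\chi$, then $V_\chi\preceq Y'$ by (1). Otherwise $V_\chi\preceq Y/Y'$. This treats extensions and finite sums. Arbitrary sums follow because $V_\chi$ is finitely generated.
\end{proof}

For a representation $Y$ of $\rU$, or a bounded complex of such, define
\[
J^m(Y)=\varinjlim_{\rU'}H^m(\rU',Y),
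\]
where $\rU'$ runs over the compact open subgroups of $\rU$ and the transition maps are corestrictions. This is a variant of the derived ordinary parts of \cite{Eme}, with no finiteness condition imposed. The $J^m$ form a cohomological functor. If $Y$ is a representation of $\rB$, then $\rT$ acts on $J^m(Y)$, and $t_{\om_i}$ acts on the image of $Y^{\rU_0}$ by $h_i$.

Since $\cind_{\rU'}^\rU A$ is the union of the $\Ind_{\rU'}^{\rU''}A$ over compact open $\rU''\supset\rU'$, Shapiro's lemma gives
\begin{equation}\label{eq:shapiro}
J^m(\cind_{\rU'}^\rU A)=H^m(\rU',A).
\end{equation}
By the Iwasawa decomposition, $V(\sig)=\bigoplus_{\mu\in\Lambda}V^\mu$ with $V^\mu=\cind_{\rU^\mu}^\rU(t_\mu\sig)$. Hence
\begin{equation}\label{eq:JV}
J^m(V(\sig))=H^m(\rU_0,\sig)\otimes_\F\F[\Lambda].
\end{equation}

\begin{lem}\label{lem:criterion}
Let $Y$ be a representation of $\rG$.
\begin{enumerate}
\item If $\rI$ acts on $v\in Y$ by $\chi$, then $hv$ is zero or is a highest weight vector of a copy of $\sig_\chi$.
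\item If $J^0(Y)$ contains a $\chi$-eigenvector for $\rT_0$ that is not $\F[\Lambda]$-torsion, then $V_\chi$ embeds in $Y$. If it contains eigenvectors for $\chi$ and $\chi'$ that are independent over $\F[\Lambda]$, then $V_\chi\oplus V_{\chi'}$ embeds in $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\rU_0\rT_0\ov\rU_m$ acts on $v$ by $\chi$, with $m\ge1$. Then $\rU^\eta\rT_0\ov\rU_{m-1}$ acts on $t_\eta v$ by $\chi$. If $m\ge2$, summing over cosets shows that $\rU_0\rT_0\ov\rU_{m-1}$ acts on $hv$ by $\chi$. If $m=1$, it shows that the opposite Iwahori subgroup $\rU_1\rT_0\ov\rU_0$ acts by $\chi$ on $v'=\sum_{u\in\rU_1/\rU^\eta}ut_\eta v$. As $hv=\sum_{u\in U(k)}uv'$, part (1) follows from \ref{H4}.

In (2), after multiplying the class by a power of $t_\eta$ we may represent it by a $\chi$-eigenvector $v\in Y^{\rU_0}$. It is fixed by some $\ov\rU_m$. By the previous paragraph, $h^mv$ defines a map $V_\chi\to Y$. By \eqref{eq:JV} this map is injective on $J^0$, so $J^0$ of its kernel vanishes. But every non-zero subrepresentation of $V_\chi$ has non-zero $J^0$, by Lemma \ref{lem:devissage}(1). So the map is injective. Given two independent classes, the same argument shows that the two images intersect trivially.
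\end{proof}

Facts \ref{H1}, \ref{H2}, \ref{H4} and both lemmas have evident analogues for a standard Levi subgroup $\rM$, with the same $\rZ$ and $\Lambda$ and the same proofs. We mark the corresponding objects by a superscript $\rM$.

\subsection{Subquotients of compact inductions}\label{sub:cind}

\begin{lem}\label{lem:move}
Let $\rM$ be the Levi subgroup attached to a simple root $\al$. Let $\sig_\rM$ be a Serre weight for $\rM$ of highest weight $\chi$, whose restriction to $\mathrm{SL}_2(k)$ is $\bigotimes_j\mathrm{Sym}^{r_j}$ with $0\le r_j\le p-1$. Put $\chi_{(j)}=\chi\al^{-p^j(r_j+1)}$. Then $V_{\chi_{(j)}}\preceq V_\chi$ for all $j$. If $\chi_{(0)}\neq\chi_{(1)}$, then $V_{\chi_{(0)}}\oplus V_{\chi_{(1)}}\preceq V_\chi$.
\end{lem}
\begin{proof}
We first work in $\rM$, whose upper unipotent subgroup we identify with $K$. Let $\mathcal F$ be the space of smooth functions $\cO_K\to\F$, with $\cO_K$ acting by translation and $\rT_0$ by $(t\phi)(x)=\chi(t)\phi(\al(t)^{-1}x)$. Write $x_j=\iota_j(x)$. Then $\sig_\rM$ is the subspace of polynomials of degree at most $r_j$ in each $x_j\bmod\varpi$, and $H^1(\cO_K,\sig_\rM)=(\mathcal F/\sig_\rM)^{\cO_K}$. Let $\phi_j$ be the reduction of
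\[
x_j^{r_j+1}\quad\text{if }r_j<p-1,\qquad\qquad (x_j^p-x_{j+1})/p\quad\text{if }r_j=p-1 .
\]
Then $\phi_j\notin\sig_\rM$, while $\phi_j(x+a)-\phi_j(x)$ lies in $\sig_\rM$ for all $a\in\cO_K$. The Teichm\"uller lift of $T(k)$ acts on $\phi_j$ by $\chi_{(j)}$. Since $\rT_1$ is pro-$p$, the space $H^1(\cO_K,\sig_\rM)$ contains a $\chi_{(j)}$-eigenvector for $\rT_0$.

The Bruhat decomposition gives an exact sequence
\[
0\to C_c^\infty(K,\F[\Lambda])\to\PS^\rM_\chi\to A\to0
\]
in which $K$ acts trivially on $A$. The first term has $J^0$ free of rank one over $\F[\Lambda]$ and has $J^1=0$. Clearly $J^0(A)=0$. The corestriction $\Hom(p^m\cO_K,A)\to\Hom(p^{m-1}\cO_K,A)$ is precomposition with multiplication by $q$. It vanishes because $f\ge2$, so $J^1(A)=0$ (compare \cite{Eme}). With $Q=\PS_\chi^\rM/V^\rM(\sig_\rM)$, we get an exact sequence
\[
0\to J^0(V^\rM(\sig_\rM))\to J^0(\PS_\chi^\rM)\to J^0(Q)\to H^1(\cO_K,\sig_\rM)\otimes\F[\Lambda]\to0 .
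\]
The first two terms are free of rank one, so the kernel of the last map is killed by some non-zero $a\in\F[\Lambda]$. If we lift an eigenvector and multiply the lift by $a$, we obtain an eigenvector in $J^0(Q)$. By Lemma \ref{lem:criterion}(2), $Q$ contains $V^\rM_{\chi_{(j)}}$, and it contains $V^\rM_{\chi_{(0)}}\oplus V^\rM_{\chi_{(1)}}$ if the two characters differ.

Now apply the exact functor $\Ind_{\rM\ov\rB}^\rG$. It takes $Q$ to a quotient of $\PS_\chi$. It takes $V^\rM_{\chi_{(j)}}$ to a non-zero subrepresentation of $\PS_{\chi_{(j)}}$, which contains $V_{\chi_{(j)}}$ by Lemma \ref{lem:devissage}(1). Finally, a finitely generated subquotient of $\PS_\chi$ is a subquotient of $V_\chi$ by \ref{H3}.
\end{proof}

\begin{thm}\label{thm:cind}
Let $\sig$ be any Serre weight, with central character $\zeta$. Every representation $\pi$ of countable dimension with central character $\zeta$ that is generated by $\pi^{\rI_1}$ is a subquotient of $V(\sig)$.
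\end{thm}
\begin{proof}
\emph{Step 1: $V(\sig')\preceq V(\sig)$ for every $\sig'$ with central character $\zeta$.} The characters $\al^{-p}$, for $\al$ simple, generate the finite group of characters of $T(k)$ that are trivial on scalars. By Lemma \ref{lem:devissage}(1) it is thus enough to show $V_{\chi\al^{-p}}\preceq V_\chi$ for all $\chi$ and $\al$. Choose $\sig_\rM$ as in Lemma \ref{lem:move}. If $r_0=p-1$, apply that lemma with $j=0$. If $r_1=0$, apply it with $j=1$. Otherwise $\chi_{(0)}$ is the highest weight of a Serre weight for $\rM$ with parameters $(p-2-r_0,r_1-1,r_2,\dots)$. Applying the lemma twice with $j=0$ then multiplies $\chi$ by $\al^{-(r_0+1)}\al^{-(p-1-r_0)}=\al^{-p}$.

\emph{Step 2: $V^{\oplus\mathbf N}\preceq V$ for $V=V(\sig)$.} After multiplying the highest weight of $\sig$ by a power of $\al$, we can take the parameters in Lemma \ref{lem:move} to be $(r_0,0,\dots,0)$ with $r_0\in\{0,1\}$, and with $r_0=0$ if $p=2$. Then $r_0+1\not\equiv p\bmod q-1$, so $\chi_{(0)}\ne\chi_{(1)}$. By Step 1, some quotient $V/R$ contains $V\oplus V$. Divide $V/R$ by the copy of $R$ in the second summand, and repeat. The $m$th quotient contains $V^{\oplus m}\oplus V$, and the first $m$ summands map isomorphically to the corresponding summands at every later stage. The direct limit is a quotient of $V$ containing $V^{\oplus\mathbf N}$.

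\emph{Step 3: $X=\cind_{\rI_1p^\Z}^\rG\mathbf 1$ embeds in a finite direct sum of representations $V(\sig')$.} Identify $X^{\rI_1}$ with the algebra $\End_\rG(X)$. By \cite{Vig}, it has a basis $\tau_w$ indexed by $N_\rG(\rT)/\rT_1p^\Z$. Let $\ell(w)$ be the number of walls between the base alcove $A_0$ and $wA_0$. If $\ell(xw)=\ell(x)+\ell(w)$, then $\tau_x\tau_w=\tau_{xw}$. Otherwise $\tau_x\tau_w$ is a combination of basis elements of length less than $\ell(x)+\ell(w)$. Let $w_0$ lift the longest element of $W$. By \ref{H4}, the image of $\tau_{w_0}$ is the compact induction of a semisimple representation of $G(k)$.

For each open Weyl chamber $D$, choose $\mu\in\Z^n$ in $-D$, and let $x_D$ lift the longest element of $Wt_{\mu}^{-1}$. Then $\tau_{x_D}$ is a right multiple of $\tau_{w_0}$, so its image lies in that of $\tau_{w_0}$. Also $x_D^{-1}A_0\subset-D$. No wall separates $A_0$ both from an alcove in $D$ and from an alcove in $-D$. Hence $\ell(x_Dw)=\ell(x_D)+\ell(w)$ whenever $wA_0\subset D$. Given $a=\sum c_w\tau_w\neq0$, take $w$ of maximal length with $c_w\ne0$, and take $D\supset wA_0$. The coefficient of $\tau_{x_Dw}$ in $\tau_{x_D}a$ is $c_w$. So $(\tau_{x_D})_D$ is injective on $X^{\rI_1}$, and therefore on $X$.

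The representation $\pi$ is a quotient of countably many copies of the $\zeta$-eigenspace of $X$. The three steps now give $\pi\preceq V(\sig)$.
\end{proof}

\subsection{The lowest alcove}\label{sub:small}

\begin{prop}\label{prop:small}
If $p>n+1$ and $\sig=F(\lam)$ is $p$-small, then $\SS(\sig)$ contains $V_\chi$ for some $\chi$.
\end{prop}

The passage to leading terms below, and the use of Kostant's theorem to control them, are in the spirit of \cite{GK}.

Let $L$ be the Weyl module over $\cO$ of highest weight $\lam$, so that $L/\varpi=\sig$. Let $\mathfrak u$ be the $\Qp$-Lie algebra of $\rU$. By the theorems of Lazard \cite{Laz} and Kostant, for every compact open $\rU'\subset\rU$ we have
\begin{equation}\label{eq:kostant}
H^m(\rU',L[1/p])=H^m(\mathfrak u,L[1/p])=\bigoplus_{w\in W^f,\ \ell(w)=m}E_w,
\end{equation}
compatibly with restriction, where $E_w$ is a line of weight $(w_j(\lam_j+\eta)-\eta)_j$. Under our hypotheses, $H^m(\rU_0,\sig)$ has the same dimension as this space for every $m$ \cite[\S2]{KP}. Hence $H^m(\rU_0,L)$ is torsion free with reduction $H^m(\rU_0,\sig)$. Order the $w$ and intersect $H^m(\rU_0,L)$ with the partial sums in \eqref{eq:kostant}. With $V=V(\sig)$, this gives by \eqref{eq:JV} a filtration of $J^m(V)$ whose graded pieces $J_w\cong\F[\Lambda]$ are indexed by the $w$ of length $m$.

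Since $\om_i$ is minuscule, $T_i=\sum_{\mu\in W\om_i}S_\mu$, where $S_\mu$ is a $\rB$-endomorphism of $V$ that maps $V^\nu$ to $V^{\nu+\mu}$.

\begin{lem}\label{lem:eigenvalues}
For $\mu\in W\om_i$, the operator $S_\mu$ preserves this filtration. It acts on $J_w$ by $t_\mu$ if $w_j\om_i=\mu$ for all $j$, and by zero otherwise.
\end{lem}
\begin{proof}
Put $a=\sum_j\RG{\lam_j,\om_i}$, and let $\delta$ be half the sum of the positive roots. Write $[g,v]$ for the translate by $g$ of $v\in L\subset\cind_\rK^\rG L$. The operator $S_\mu$ lifts to the $\rB$-endomorphism of $\cind_\rK^\rG L$ given by
\[
[1,v]\mapsto\sum_{u\in\rU_0/(\rU_0\cap\rU^\mu)}[ut_\mu,\,p^a(ut_\mu)^{-1}v].
\]
The sum has $q^{\RG{\delta,\mu+\om_i}}$ terms. Take a compact open $\rU'$ containing $\rU_0$ and $\rU^\mu$. On $J^m(V)$, the operator $S_\mu$ is $t_\mu$ times the reduction of
\[
P:H^m(\rU_0,L)=H^m(\rU',\Ind_{\rU_0}^{\rU'}L)\xrightarrow{S_\mu}H^m(\rU',\Ind_{\rU^\mu}^{\rU'}t_\mu L)=H^m(\rU^\mu,t_\mu L)\xrightarrow{t_\mu^{-1}}H^m(\rU_0,L).
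\]
The $\rG$-map $e:\cind_\rK^\rG L\to L[1/p]$ given by $[g,v]\mapsto gv$ satisfies $e\circ S_\mu=p^aq^{\RG{\delta,\mu+\om_i}}e$. On the groups above, $e$ induces corestriction to $\rU'$, which under \eqref{eq:kostant} is multiplication by the index. As $[\rU':\rU^\mu]=q^{\RG{2\delta,\mu}}[\rU':\rU_0]$, we find
\[
q^{\RG{2\delta,\mu}}\,t_\mu\circ P=p^aq^{\RG{\delta,\mu+\om_i}}\quad\text{on }H^m(\mathfrak u,L[1/p]).
\]
So $P$ acts on $E_w$ by $p^c$ with $c=\sum_j\RG{\lam_j+\delta,\om_i-w_j^{-1}\mu}$. Each $\lam_j+\delta$ is strictly dominant. Hence $c\ge0$, with equality exactly when $w_j\om_i=\mu$ for all $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Put $r=n-1$. Let $C$ be the Koszul complex of $T_1,\dots,T_r$ on $V$, placed in degrees $[-r,0]$, so that $H^0(C)=\SS(\sig)$. In the copy of $V$ indexed by $A\subset\{1,\dots,r\}$, give $V^\mu$ the multidegree $\nu=\mu+\sum_{i\in A}\om_i$ and the height $\RG{2\delta,\nu}$. The terms of height at most $b$ form a subcomplex $C_{\le b}$ of $\rU$-representations. The associated graded complex $\mathrm{gr}\,C$ is the Koszul complex of $S_{\om_1},\dots,S_{\om_r}$.

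If $\ell(w)<r$, some simple reflection $s_i$ occurs in none of the $w_j$. Then $T_i$ and $S_{\om_i}$ are invertible on $J_w$, by Lemma \ref{lem:eigenvalues}. So for $m<r$ both Koszul complexes on $J^m(V)$ are acyclic. The hypercohomology spectral sequences now show that $J^m(\mathrm{gr}\,C)=0$ for $m<0$, and that the projection $C\to V[r]$ induces an isomorphism
\begin{equation}\label{eq:J0C}
J^0(C)\cong\{x\in J^r(V):T_1x=\dots=T_rx=0\}.
\end{equation}
Take $w=(s_1\cdots s_r,1,\dots,1)$, which has length $r$. The element $s_1\cdots s_r$ fixes none of $\om_1,\dots,\om_r$, and $f\ge2$. So every $T_i$ vanishes on $J_w$. The $T_i$ commute and $J^r(V)$ is finite free over $\F[\Lambda]$, so their common kernel is non-zero. Thus $J^0(C)$ is non-zero and torsion free, and it contains an eigenvector for $\rT_0$. By Lemma \ref{lem:criterion}(2), it remains to show that $J^0(C)\to J^0(\SS(\sig))$ is injective.

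The part of $\mathrm{gr}\,C$ of a given multidegree is compactly induced from a bounded complex $A^\bullet$ of representations of some compact open $\rU'$. By \eqref{eq:shapiro}, $H^m(\rU',A^\bullet)=0$ for $m<0$. The lowest non-zero cohomology group of $A^\bullet$ has non-zero $\rU'$-invariants, so it cannot lie in negative degree. Hence $\mathrm{gr}\,C$ has cohomology only in degree $0$, and so does $C/C_{\le b}$ for every $b$. Therefore $J^0(C)\to J^0(C/C_{\le b})$ factors through $J^0(\SS(\sig))$. If $x\in J^0(C)$ dies in $J^0(\SS(\sig))$, it follows that its image in $J^r(V)=\bigoplus_\mu J^r(V^\mu)$ has no component of height greater than $b$, for every $b$. So $x=0$ by \eqref{eq:J0C}.
\end{proof}

\section{The Emerton--Gee stack}\label{sec:stack}

\subsection{Review}
We use the conventions of \cite{FLLMR}. In particular, the cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. Let $\cX_{n,\red}$ be the reduced Emerton--Gee stack \cite{EG}. It is an algebraic stack of finite type over $\F$, and its $\Fpbar$-points are the $n$-dimensional representations of $G_K$.

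We call $\chi=(\chi^1,\dots,\chi^n)$ \emph{$m$-deep} if $\sig_\chi$ is. View the $\chi^a$ as characters of inertia by class field theory, and put $\theta_a(\chi)=\chi^a\ov\varepsilon^{\,n-a}$. Let $\cX^\chi$ be the $p$-adic formal stack of potentially crystalline representations of Hodge type $\eta$ and inertial type $\bigoplus_a[\chi^a]$, where brackets denote Teichm\"uller lifts. Let $R^\chi_{\rhobar}$ be the corresponding framed deformation ring, which is versal for $\cX^\chi$ at $\rhobar$. For $3n$-deep $\chi$ we have the following; see \cite[\S\S3.2, 3.3]{FLLMR}, which rest on \cite[Lemma 7.4.6]{LLLM} and \cite[\S4.2]{Lee}.
\begin{enumerate}[label=(X\arabic*)]
\item\label{X1} Consider the $\rhobar$ with an increasing full flag whose graded pieces restrict to $\theta_1(\chi),\dots,\theta_n(\chi)$ on inertia. They are the points of an irreducible open substack $\cU(\chi)$ of the special fiber of $\cX^\chi$. Its closure $\cC(\chi)$ is the irreducible component of $\cX_{n,\red}$ labeled by $\sig_\chi$.
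\item\label{X2} For $1\le a\le n$ there is a function $f_a^\chi\in\cO(\cX^\chi)$ whose value at a characteristic zero point $\rho$ is the normalized product of the Frobenius eigenvalues on the $[\chi^1],\dots,[\chi^a]$-parts of its Weil--Deligne representation.
\end{enumerate}
By weak admissibility, $f_a^\chi(\rho)$ is a unit if and only if $\rho$ has a subrepresentation $\rho_a$ of inertial type $[\chi^1]\oplus\dots\oplus[\chi^a]$ and Hodge--Tate weights $n-1,\dots,n-a$. Those $\rho_a$ that exist are nested, and
\begin{equation}\label{eq:fa}
f_a^\chi(\rho)=\pm\det\rho_a(\mathrm{Fr})
\end{equation}
for a fixed Frobenius element $\mathrm{Fr}$, with a sign depending only on $a$ and $\chi$. Deepness also ensures that
\begin{equation}\label{eq:generic}
\theta_a(\chi)/\theta_b(\chi)\notin\{1,\ov\varepsilon\}\quad\text{for }a\ne b.
\end{equation}

\subsection{Intersection of two components}\label{sub:two}
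Let $\chi$ be $(3n+1)$-deep, write $\sig_\chi=F(\lam)$, and fix $1\le i\le n-1$. Put
\[
\chi'=s_i\cdot\chi:=\chi\,\al_i^{-\RG{\lam_0+\eta,\al_i^\vee}}.
\]
A $p$-restricted weight for $\chi'$ is obtained by replacing $\lam_0+\eta$ by $s_i(\lam_0+\eta)+p\nu$ and $\lam_1$ by $\lam_1-\nu$. Here $\nu=\om_i-e\om_{i-1}-e'\om_{i+1}$ for suitable $e,e'\in\{0,1\}$, with $\om_0=0$. As $|\RG{\nu,\beta^\vee}|\le1$ for all roots $\beta$, the depth drops by at most one.

We recall what is known when $n=2$. The weight $\sig_{\chi'}$ is a constituent of $\Ind_{B(k)}^{G(k)}\chi$ \cite[\S2]{BP}. A representation $\rhobar\in\cU(\chi')$ lies on the component labeled by a weight if and only if that weight is in its set $W(\rhobar)$ of Serre weights \cite[\S8.6]{EG}. The following statements are in \cite[Appendix A]{Bre14} and \cite[\S7]{EGS}.
\begin{enumerate}[label=(X\arabic*),start=3]
\item\label{X3} Let $n=2$. For any characters $\psi_1,\psi_2$ restricting to $\theta_1(\chi'),\theta_2(\chi')$, there is an extension $\rhobar$ of $\psi_2$ by $\psi_1$ with $W(\rhobar)=\{\sig_\chi,\sig_{\chi'}\}$. (Such extensions form a dense open subset of a hyperplane in $\Ext^1(\psi_2,\psi_1)$.) For such $\rhobar$, the ring $R^\chi_{\rhobar}$ is a power series ring over $\cO[[X,Y]]/(XY-p)$. For every $\rhobar\in\cU(\chi')$ it is non-zero.
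\end{enumerate}
For general $n$, parabolic induction from the Levi subgroup attached to $\al_i$ gives
\begin{equation}\label{eq:JH}
\sig_{\chi'}\in\JH\big(\Ind_{B(k)}^{G(k)}\chi\big).
\end{equation}

\begin{defn}
For $\rhobar\in\cU(\chi')$, let $\rhobar^{(i)}$ be the twist by $\ov\varepsilon^{\,i+1-n}$ of the two-dimensional subquotient in positions $i,i+1$ of its flag. Let $\cD_i(\chi)\subset\cU(\chi')$ be the constructible set where $W(\rhobar^{(i)})$ consists of exactly the two weights in \ref{X3} for the character $(\chi^i,\chi^{i+1})$.
\end{defn}

\begin{prop}\label{prop:rings}
\begin{enumerate}
\item If $\rhobar\in\cU(\chi)$, then $R^\chi_{\rhobar}$ is formally smooth over $\cO$. Moreover $\cU(\chi)$ is the locus where all $f_a^\chi$ are non-zero.
\item If $\rhobar\in\cD_i(\chi)$, then $R^\chi_{\rhobar}$ is formally smooth over $\cO[[X,Y]]/(XY-p)$. The components of the special fiber of $\cX^\chi$ through $\rhobar$ are $\cC(\chi)$ and $\cC(\chi')$.
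\item On $\cD_i(\chi)$ we have $f_i^\chi=0$, and $f_a^\chi=\pm f_a^{\chi'}$ for $a\ne i$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\rhobar\in\cU(\chi')$, and forget the $i$th step of its flag. Consider framed lifts of $\rhobar$ together with a lift of this partial flag, such that each graded piece is potentially crystalline with the Hodge--Tate weights and inertial type prescribed by $\eta$ and $\chi$ in its positions. Let $R'$ represent them. By \eqref{eq:generic} for $\chi'$ and Tate duality, $\Hom$ and $\Ext^2$ vanish between distinct graded pieces of $\rhobar$. The vanishing of $\Hom$ makes $R'$ a quotient of the universal framed deformation ring. The vanishing of $\Ext^2$ makes it formally smooth over the ring $R_2$ that \ref{X3} attaches to $\rhobar^{(i)}$. In particular $R'$ is non-zero, reduced and $\cO$-flat.

The Hodge--Tate weights decrease strictly along the flag, so characteristic zero points of $R'$ are de Rham \cite[\S1]{Nek}. They are potentially crystalline because the $\chi^a$ are distinct. So $R'$ is a quotient of $R^\chi_{\rhobar}$. It follows that $f_a^\chi$ is a unit of the local ring $R^\chi_{\rhobar}$ for $a\ne i$. Hence every characteristic zero point of $R^\chi_{\rhobar}$ has a partial flag of the above kind, and by \eqref{eq:generic} it lifts the given one. Thus $R^\chi_{\rhobar}=R'$. The same argument with full flags proves (1).

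We have proved the first assertion of (2), and that $\cC(\chi')\subset\cX^\chi$. The equalities $f_a^\chi=\pm f_a^{\chi'}$ follow from \eqref{eq:fa}. Since $f\ge2$, the character $\theta_i(\chi')$ differs from both $\theta_i(\chi)$ and $\theta_{i+1}(\chi)$. So $\rhobar\notin\cU(\chi)$, and $f_i^\chi(\rhobar)=0$ by (1). This proves (3).

Now let $\rhobar\in\cD_i(\chi)$. Then $\rhobar^{(i)}$ lies on the component $\cC(\chi^i,\chi^{i+1})$ of $\cX_{2,\red}$, so the function $f_1$ for $\GL_2$ is not nilpotent in $R_2/\varpi$. In $R'$ it is a unit multiple of $f_i^\chi$. Hence $\prod_af_a^\chi$ is not nilpotent in $R^\chi_{\rhobar}/\varpi$, and $\rhobar\in\cC(\chi)$ by (1). No third component passes through $\rhobar$, since $R^\chi_{\rhobar}/\varpi$ has two minimal primes.
\end{proof}

\subsection{A chain of specializations}\label{sub:chain}
Let $\chi_0$ be $4n$-deep. Define $\chi_i=s_i\cdot\chi_{i-1}$ for $1\le i\le n-1$. All these characters are $(3n+1)$-deep. Put $\sig_i=\sig_{\chi_i}$ and $\cD_i=\cD_i(\chi_{i-1})\subset\cU(\chi_i)$.

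\begin{prop}\label{prop:chain}
There are specializations $x_0\rightsquigarrow x_1\rightsquigarrow\dots\rightsquigarrow x_n\rightsquigarrow y$ in $|\cX_{n,\red}|$ with the following properties.
\begin{enumerate}
\item $x_0\in\cU(\chi_0)$, and $x_i\in\cD_i$ for $1\le i\le n-1$.
\item $x_n,y\in\cU(\chi_{n-1})$, and $y$ is an $\F$-point that is a direct sum of characters.
\item The values $f_a^{\chi_{n-1}}(x_n)$ for $a<n$ are algebraically independent over $\F$, and $f_n^{\chi_{n-1}}(x_n)=1$.
\item $f_a^{\chi_0}(x_n)=0$ for $a<n$, and $f_n^{\chi_0}(x_n)=\pm1$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\cZ_0=\cU(\chi_0)$. For $1\le i\le n-1$, let $\cZ_i\subset\cD_i$ be the locus of representations $\psi_1\oplus\dots\oplus\psi_{i-1}\oplus\ov r$ in which the first $i-1$ characters split off. Let $\cZ_n$ be the locus of direct sums of characters in $\cU(\chi_{n-1})$. These sets are constructible, being images of constructible sets under direct sum morphisms.

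We claim that $\cZ_{i+1}\subset\ov{\cZ_i}$. For $i=0$ this is in Proposition \ref{prop:rings}(2). Let $i\ge1$, and let $\xi$ be the character for $\GL_{n-i}$ formed by the last $n-i$ entries of $\chi_i$. Take characters $\psi_a$ restricting to $\theta_a(\chi_i)$ for $a\le i$. Take $\ov s\in\cU(\xi)$, with first character $\psi_{i+1}$. By \eqref{eq:generic}, the restriction map $\Ext^1(\ov s,\psi_i)\to\Ext^1(\psi_{i+1},\psi_i)$ is surjective. So by \ref{X3} there is an extension $\ov r$ of $\ov s$ by $\psi_i$ with $\psi_1\oplus\dots\oplus\psi_{i-1}\oplus\ov r\in\cZ_i$. Scaling its class to zero shows that
\[
\psi_1\oplus\dots\oplus\psi_i\oplus\ov s\in\ov{\cZ_i}.
\]
For $i=n-1$ this is the claim. For $i<n-1$, the same membership holds by continuity for all $\ov s\in\cC(\xi)$. This includes all $\ov s\in\cD_1(\xi)$, by Proposition \ref{prop:rings}(2) for $\GL_{n-i}$, and the claim follows.

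The set $\cZ_n$ is the image of a torus of unramified twists. By \eqref{eq:fa}, the $f_a^{\chi_{n-1}}$ are coordinates on this torus. Let $x_n$ be the image of the generic point of the locus $f_n^{\chi_{n-1}}=1$, and let $y$ be the image of an $\F$-point of that locus. A point in the closure of a constructible set has a generization in the set. So we can choose $x_i\in\cZ_i$ successively for $i=n-1,\dots,0$.

Finally, $x_n$ lies in the closure of every $\cD_i$, so the identities of Proposition \ref{prop:rings}(3) hold at $x_n$. For $a<n$ they give $f_a^{\chi_0}(x_n)=\pm f_a^{\chi_{a-1}}(x_n)=0$. They also give $f_n^{\chi_0}(x_n)=\pm f_n^{\chi_{n-1}}(x_n)$.
\end{proof}

\section{Global methods}\label{sec:global}

\subsection{Global setup}
We keep the notation of \S\ref{sub:chain}, and $\chi$ denotes one of the $\chi_i$. Deepness forces $p>2n$. The representation $y$ has a lift in $\cX^{\chi_{n-1}}$ that is a direct sum of characters, and hence is potentially diagonalizable. Starting from this lift, \cite[\S2]{CEGGPS} patches automorphic forms on a definite unitary group. The result is a ring $R_\infty$ and a finitely generated $R_\infty[[\rK]]$-module $M_\infty$ with a compatible $R_\infty$-linear action of $\rG$. At the other places above $p$ we use the ring $R_y^{\chi_{n-1}}$, which is formally smooth. So $R_\infty$ is a power series ring over the framed deformation ring $R_y^\square$. Put
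\[
R_\infty^\chi=R_\infty\otimes_{R_y^\square}R_y^\chi,\qquad\Sigma_\chi=\Ind_\rI^\rK[\chi],\qquad M(A)=M_\infty\otimes_{\cO[[\rK]]}A,
\]
where $\Sigma_\chi$ has coefficients in $\cO$. With the normalizations of \cite{FLLMR}, the following hold; see \cite[\S2, Lemmas 4.17 and 4.18, \S5]{CEGGPS}, and \cite[Theorem 7.1.1]{Lee} for the last.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The functor $M$ is exact, and $M(\Sigma_{\chi_{n-1}})\ne0$.
\item\label{M2} $M(\Sigma_\chi)$ is zero or maximal Cohen--Macaulay over $R_\infty^\chi$, of generic rank at most one. For $\sig\in\JH(\Sigma_\chi/\varpi)$, the module $M(\sig)$ is zero or maximal Cohen--Macaulay over $R_\infty^\chi/\varpi$.
\item\label{M3} The operator $h_a$ acts on $M(\Sigma_\chi)$ as $f_a^\chi$, and so $T_a$ acts on $M(\sig_\chi)$ as $f_a^\chi$. Here $1\le a\le n$, and $T_n=h_n$ is the action of $p\in\rZ$.
\end{enumerate}

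The ring $R_\infty$ is versal for the Emerton--Gee stack at $y$. Let $\ov R$ be its quotient corresponding to $\cX_{n,\red}$. Since $\cX_{n,\red}$ is algebraic, we get a flat morphism $\Spec\ov R\to\cX_{n,\red}$. Likewise $\Spec R_\infty^\chi/\varpi$ is flat over the special fiber of $\cX^\chi$, and as a set it is the preimage of $\cX^\chi$ in $\Spec\ov R$. By flatness we can choose primes
\[
\fp_0\subset\fp_1\subset\dots\subset\fp_n
\]
of $\ov R$ lying over $x_0,\dots,x_n$. We regard primes of $\ov R$ as primes of $R_\infty$.

\subsection{Serre weights along the chain}

\begin{lem}\label{lem:support}
Let $\fp\in\Spec\ov R$ lie over $\cU(\chi)$ or over some $\cD_i(\chi)$. Suppose that $M(\sig)_\fp\ne0$ for some $\sig\in\JH(\Sigma_\chi/\varpi)$.
\begin{enumerate}
\item $M(\sig_\chi)_\fq\ne0$ for every prime $\fq\subset\fp$ of $\ov R$ lying over $\cU(\chi)$.
\item For every minimal prime $\fq\subset\fp$ of $R_\infty^\chi/\varpi$, exactly one $\sig\in\JH(\Sigma_\chi/\varpi)$ has $M(\sig)_\fq\ne0$.
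\end{enumerate}
\end{lem}
\begin{proof}
We first show that $(R_\infty^\chi)_\fp$ is normal, and reduced modulo $\varpi$. Choose a smooth chart $\Spf A\to\cX^\chi$ through $y$. The ring $A$ is topologically of finite type over $\cO$, hence excellent \cite{Val}. Two versal rings at $y$ become isomorphic over $\cX^\chi$ after adjoining variables (and enlarging $\F$). So there is a regular homomorphism from $A$ to a power series ring over $R_\infty^\chi$, compatible with the maps to $\cX^\chi$. A prime above $\fp$ in this power series ring contracts to a prime $\fp'$ of $A$ in the preimage of $\cU(\chi)\cup\cD_i(\chi)$. That preimage is constructible in the Jacobson scheme $\Spec A/\varpi$, so it contains a closed point specializing $\fp'$. By Proposition \ref{prop:rings}, $A$ is normal with reduced special fiber at this closed point, and hence at $\fp'$. Both properties ascend along regular maps and descend along faithfully flat ones.

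By hypothesis and \ref{M2}, $M(\Sigma_\chi)_\fp$ is now torsion free of rank one over the domain $(R_\infty^\chi)_\fp$. For $\fq$ as in (2), the ring $(R_\infty^\chi)_\fq$ is a discrete valuation ring with uniformizer $\varpi$. So $M(\Sigma_\chi/\varpi)_\fq$ has length one, which proves (2). For $\fq$ as in (1), the module $M(\Sigma_\chi/\varpi)_\fq$ is non-zero, and $h$ acts invertibly on it by \ref{M3}. But $h$ factors through $M(\sig_\chi)$, by Lemma \ref{lem:criterion}(1), whose proof does not use the action of $\rZ$.
\end{proof}

\begin{prop}\label{prop:weights}
We have $M(\sig_0)_{\fp_0}\ne0$. For $1\le i\le n-1$, if $\sig\in\JH(\Sigma_{\chi_{i-1}}/\varpi)$ and $M(\sig)_{\fp_i}\ne0$, then $\sig\in\{\sig_{i-1},\sig_i\}$.
\end{prop}
\begin{proof}
We prove the following by descending induction on $0\le i\le n-1$:
\begin{equation}\label{eq:ind}
M(\sig_i)_\fq\ne0\quad\text{for every prime $\fq\subset\fp_{i+1}$ of $\ov R$ lying over $\cU(\chi_i)$.}
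\end{equation}
For $i=n-1$, apply Lemma \ref{lem:support}(1) to the maximal ideal, using \ref{M1}. Suppose that \eqref{eq:ind} holds for some $i\ge1$. Since $x_i\in\cU(\chi_i)$, we get $M(\sig_i)_{\fp_i}\ne0$. By \eqref{eq:JH}, Lemma \ref{lem:support} then applies to $\chi_{i-1}$ and $\fp_i$, and its first part is \eqref{eq:ind} for $i-1$. The case $i=0$ gives the first assertion.

Let $\sig$ be as in the second assertion. By \ref{M2}, $M(\sig)_\fq\ne0$ for some minimal prime $\fq\subset\fp_i$ of $R_\infty^{\chi_{i-1}}/\varpi$. By flatness and Proposition \ref{prop:rings}(2), $\fq$ lies over the generic point of $\cC(\chi_{i-1})$ or of $\cC(\chi_i)$. By \eqref{eq:ind}, $M(\sig_{i-1})_\fq$ or $M(\sig_i)_\fq$ is non-zero. Now apply Lemma \ref{lem:support}(2).
\end{proof}

\section{The main result}

\begin{thm}\label{thm:main}
Let $\sig$ be a Serre weight with central character $\zeta$ that satisfies (a), (b) or (c) of Theorem \ref{thm:intro}. Then $V_\chi\preceq\SS(\sig)$ for some $\chi$. Consequently, every smooth $\Fpbar$-representation $\pi$ of countable dimension with central character $\zeta$ that is generated by $\pi^{\rI_1}$ is a subquotient of $\SS(\sig)$.
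\end{thm}
\begin{proof}
The second assertion follows from the first and Theorem \ref{thm:cind}, and it suffices to prove the first over $\F$. Case (b) is Proposition \ref{prop:small}.

In case (c), let $\chi$ be the highest weight of $\sig$. The proof of Lemma \ref{lem:move} embeds $V_{\chi_{(0)}}$ in $\PS_\chi/V(\sig)$. By \ref{H1}--\ref{H3}, $V(\sig)[T_1^{-1}]$ contains $a\PS_\chi$ for some non-zero $a\in\F[\Lambda]$. So $\PS_\chi/V(\sig)[T_1^{-1}]$ has finite length, which $V_{\chi_{(0)}}$ does not. The representation $V(\sig)[T_1^{-1}]/V(\sig)$ is a union of successive extensions of $\SS(\sig)$. Lemma \ref{lem:devissage}(2) gives $V_{\chi_{(0)}}\preceq\SS(\sig)$.

We turn to case (a), and apply \S\ref{sub:chain} and \S\ref{sec:global} with $\sig_0=\sig$. Let $\widehat R$ be the completed local ring of $R_\infty/\varpi$ at $\fp_n$, with residue field $\kappa$, and let $\mathcal E$ be the injective hull of $\kappa$. By flatness, the $\fp_i$ lift to a chain of primes $\widehat\fp_i$ of $\widehat R$. Put
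\[
\Pi=\varinjlim_H\Hom_{R_\infty}\big((M_\infty)_H,\mathcal E\big),
\]
where $H$ runs over the compact open subgroups of $\rG$. This is a smooth representation of $\rG$ over $\widehat R$. For a finite-dimensional smooth representation $A$ of $\rK$ over $\F$, the Matlis dual of $\Hom_\rK(A,\Pi)$ is $M(A)\otimes_{R_\infty}\widehat R$.

Let $\Pi'\subset\Pi$ be the subrepresentation generated by all copies of $\sig_0|_\rK$. It is stable under $\widehat R$. Let $N(A)$ be the Matlis dual of $\Hom_\rK(A,\Pi')$. The functor $N$ is right exact, and $N(A)$ is a quotient of $M(A)\otimes\widehat R$, with equality for $A=\sig_0$.

\emph{We claim that $\widehat\fp_i$ lies in the support of $N(\sig_i)$ for $0\le i\le n-1$.} For $i=0$ this follows from Proposition \ref{prop:weights}. For the inductive step we use weight cycling \cite{EGH}, in the form given in \cite[\S2.2]{FLLMR}. It provides a representation $C_i$ of $G(k)$ and a surjection
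\[
\cind_\rK^\rG C_i\twoheadrightarrow(\cind_\rK^\rG\sig_{i-1})/T_i,\qquad\text{with }\ \JH(C_i)\subset\JH(\Sigma_{\chi_{i-1}}/\varpi)\setminus\{\sig_{i-1}\}.
\]
Apply $\Hom_\rG(-,\Pi')$ and dualize. By \ref{M3} we obtain a surjection
\[
N(C_i)\twoheadrightarrow N(\sig_{i-1})/f_i^{\chi_{i-1}}N(\sig_{i-1}).
\]
The support of $N(\sig_{i-1})$ contains $\widehat\fp_{i-1}$, and hence $\widehat\fp_i$. The function $f_i^{\chi_{i-1}}$ vanishes at $x_i$ by Proposition \ref{prop:rings}(3). By Nakayama's lemma, $\widehat\fp_i$ lies in the support of $N(C_i)$. It therefore lies in the support of $N(\sig')$ for some $\sig'\in\JH(C_i)$. Then $M(\sig')_{\fp_i}\ne0$, and Proposition \ref{prop:weights} forces $\sig'=\sig_i$. This proves the claim.

In particular $\Hom_\rK(\sig_{n-1},\Pi')\ne0$. Choose a non-zero element killed by the maximal ideal of $\widehat R$, and let $v\in\Pi'$ be the image of a highest weight vector. By \ref{M3}, $h_a$ acts on the line $\kappa v$ by the image of $f_a^{\chi_{n-1}}$ in $\kappa$. By Proposition \ref{prop:chain}(3), $p\in\rZ$ fixes $v$, and no non-zero polynomial in $h_1,\dots,h_{n-1}$ over $\F$ kills $v$. So the class of $v$ in $J^0$ is not $\F[\Lambda]$-torsion. Lemma \ref{lem:criterion}(2), applied to the subrepresentation generated by $v$, gives
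\[
V_{\chi_{n-1}}\hookrightarrow\Pi'.
\]

On the other hand, every element of $\Hom_\rK(\sig_0,\Pi)$ is killed by a power of $\fp_n$. By Proposition \ref{prop:chain}(4) and \ref{M3}, it is killed by a power of the ideal $\mathfrak n=(T_1,\dots,T_{n-1},T_n-t)$, where $t=\pm1$ is fixed. Thus $\Pi'$ is a sum of quotients of the representations $(\cind_\rK^\rG\sig_0)/\mathfrak n^m$. Since $p\in\rZ$ fixes $v\in\Pi'$, we must have $t=1$. Each of these representations is then a successive extension of quotients of $\SS(\sig)$. By Lemma \ref{lem:devissage}(2), $V_{\chi_{n-1}}\preceq\SS(\sig)$.
\end{proof}

\begin{rmk}\label{rmk:scope}
The hypothesis $f\ge2$ enters in Lemma \ref{lem:move}, in the choice of $w$ in Proposition \ref{prop:small}, and in \S\ref{sub:two}. For $n=2$ it cannot be dropped, by \cite{Bre03}. We do not determine the constituents of $\SS(\sig)$ for $\GL_n(\Qp)$ with $n\ge3$, for ramified $K$, or, when $n\geq3$, for weights satisfying neither (a) nor (b). For such weights and our fields $K$, Theorem \ref{thm:cind} reduces the problem to finding a single compact induction of a Serre weight among the subquotients of $\SS(\sig)$.
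\end{rmk}

\begin{thebibliography}{CEGGPS}

\bibitem[Bre03]{Bre03} C.~Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Qp)$. I}, Compositio Math. 138 (2003).

\bibitem[Bre14]{Bre14} C.~Breuil, \emph{Sur un probl\`eme de compatibilit\'e local-global modulo $p$ pour $\GL_2$}, J. Reine Angew. Math. 692 (2014).

\bibitem[BP12]{BP} C.~Breuil and V.~Pa\v{s}k\={u}nas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. 216 (2012).

\bibitem[CEGGPS]{CEGGPS} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v{s}k\={u}nas and S.~W.~Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).

\bibitem[Eme10]{Eme} M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups II. Derived functors}, Ast\'erisque 331 (2010).

\bibitem[EG23]{EG} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, 2023.

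\bibitem[EGH13]{EGH} M.~Emerton, T.~Gee and F.~Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. 162 (2013).

\bibitem[EGS15]{EGS} M.~Emerton, T.~Gee and D.~Savitt, \emph{Lattices in the cohomology of Shimura curves}, Invent. Math. 200 (2015).

\bibitem[FLLMR]{FLLMR} Z.~Feng, H.~Lee, R.~Li, V.~McDonald and N.~Reddy, \emph{Non-admissibility of some universal supersingular representations}, arXiv:2605.17836.

\bibitem[GK14]{GK} E.~Gro\ss e-Kl\"onne, \emph{On the universal module of $p$-adic spherical Hecke algebras}, Amer. J. Math. 136 (2014).

\bibitem[Hen19]{Hen} Y.~I.~Hendel, \emph{On the universal mod $p$ supersingular quotients for $\GL_2(F)$ over $\Fpbar$ for a general $F/\Qp$}, J. Algebra 519 (2019).

\bibitem[HV12]{HV} G.~Henniart and M.-F.~Vign\'eras, \emph{Comparison of compact induction with parabolic induction}, Pacific J. Math. 260 (2012).

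\bibitem[Her11]{Her} F.~Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. 186 (2011).

\bibitem[KP]{KP} K.~Kozio\l{} and C.~P\'epin, \emph{Derived Satake morphisms for $p$-small weights in characteristic $p$}, arXiv:2407.11269.

\bibitem[Laz65]{Laz} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem[LLLM23]{LLLM} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem[Lee]{Lee} H.~Lee, \emph{Spectral mod $p$ Satake isomorphism for $\GL_n$}, preprint; numbering as cited in \cite{FLLMR}.

\bibitem[Mor12]{Mor} S.~Morra, \emph{On some representations of the Iwahori subgroup}, J. Number Theory 132 (2012).

\bibitem[Nek93]{Nek} J.~Nekov\'a\v{r}, \emph{On $p$-adic height pairings}, S\'eminaire de Th\'eorie des Nombres, Paris, 1990--91, Progr. Math. 108, 1993.

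\bibitem[Sch14]{Sch} M.~M.~Schein, \emph{On the universal supersingular mod $p$ representations of $\GL_2(F)$}, J. Number Theory 141 (2014).

\bibitem[Val76]{Val} P.~Valabrega, \emph{A few theorems on completion of excellent rings}, Nagoya Math. J. 61 (1976).

\bibitem[Vig05]{Vig} M.-F.~Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular $\Fpbar$-representations}, Math. Ann. 331 (2005).

\end{thebibliography}
\end{document}
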